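\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\gt}{\mathrm{gt}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Independent Galois Groups under Specialization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose a polynomial $f(t_1,\ldots,t_r,x)$ over $\Q$ has an arbitrary Galois group $G$. In how many independent ways can $G$ drop at once when the parameters are specialized? We show that the group left by a dominant rational substitution lies in at most $c(r,d)$ subgroups of index at most $d$, and maps onto all but $c(r)$ of the simple quotients of $G$ of Lie type. Under the Bombieri--Lang conjecture, the same holds for all rational specializations outside a hypersurface. The proof rests on a replacement for the Riemann--Hurwitz formula in dimension $r$, which shows that fiber products of sufficiently many independent covers are of general type.
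\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Consider a separable polynomial $f(\bt,x)$ over the field $\Q(\bt)$ of rational functions in parameters $\bt=(t_1,\ldots,t_r)$, with Galois group $G$. By Hilbert's irreducibility theorem, most specializations $\bt\mapsto \bt_0\in\Q^r$ keep the group $G$. A smaller group $H$ can nevertheless occur on a Zariski dense set of points, and it can fall short of $G$ in several independent ways. For instance, the substitution $t_i=s_i^3-s_i$ gives a root to each of the $r$ cubic factors of $\prod_i(x^3-x-t_i)$. One expects each such drop to use up some of the freedom in the parameters. Is the number of simultaneous drops bounded in terms of $r$, however complicated $f$ is?

For $r=1$, questions of this kind concern subcovers of genus at most $1$, and much is known. Monderer and Neftin \cite{MN} list the groups $H$ that occur infinitely often when $G$ is a large alternating or symmetric group. They build on the classification of primitive monodromy groups of bounded genus, completed by Neftin and Zieve \cite{NZ}. Kadets and Neftin \cite{KN} treat specializations at algebraic points of curves. These works rely on the Riemann--Hurwitz formula for curves. For $r>1$, the theorems of Prokhorov--Shramov \cite{PrS} and Birkar \cite{Bir} on finite groups of birational maps give a bound when the drops come from Galois subcovers, as they do for quadratic factors. They do not apply to cubic factors, where the subcovers need not have any automorphisms. We obtain a bound for every $r$ and every $G$.

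\begin{thm}\label{thm:spec}
For all $r,d\geq 1$ there is a constant $c=c(r,d)$ with the following property. Let $f\in\Q(t_1,\ldots,t_r)[x]$ have Galois group $G$, and let $H\leq G$. Suppose that either
\begin{enumerate}
\item[(a)] $H$ is the Galois group of $f(u_1,\ldots,u_r,x)$ over a rational function field $\Q(\bs)$, for some algebraically independent $u_1,\ldots,u_r\in\Q(\bs)$; or
\item[(b)] $H$ is the Galois group of $f(\bt_0,x)$ for a Zariski dense set of $\bt_0\in\Q^r$, and the Bombieri--Lang conjecture holds in dimension at most $r$.
\end{enumerate}
Then:
\begin{enumerate}
\item $H$ is contained in at most $c$ subgroups of $G$ of index at most $d$;
\item $H$ maps onto $G/\Gamma$ for all but at most $c$ of the normal subgroups $\Gamma$ such that $G/\Gamma$ is a nonabelian simple group other than $A_n$, $n>d$.
\end{enumerate}
\end{thm}

Galois groups of specializations are viewed as subgroups of $G$ up to conjugacy. The Bombieri--Lang conjecture is used in its weak form: over a number field, the rational points of a positive dimensional variety of general type are not Zariski dense. The constant does not depend on $G$, on the degrees of $f$, or on the singularities of its discriminant. In (2), one constant serves for the groups of Lie type of all ranks over all finite fields.

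\subsubsection*{Fiber products and subfields of general type}
A \emph{cover} is a dominant generically finite map $X\to Y$ of irreducible complex varieties. Its \emph{fixed point ratio} is the largest proportion of a general fiber that is fixed by a nontrivial element of the monodromy group. Covers of $Y$ are \emph{independent} if their function fields are linearly disjoint over $\C(Y)$. By their fiber product we mean its unique component dominating $Y$. The following geometric statement is the heart of the paper.

\begin{thm}\label{thm:product}
For every $r\geq 1$ and $0<\beta<1$ there is an integer $m$ with the following property. Let $X_1,\ldots,X_m$ be independent covers of an $r$-dimensional variety $Y$. Suppose that each has fixed point ratio at most $\beta$ and Galois closure of general type. Then $X_1\times_Y\cdots\times_Y X_m$ is of general type.
\end{thm}

No bound is placed on the degrees of the covers or of their branch loci. By Liebeck and Saxl \cite{LS}, $\beta=2/3$ is admissible for every primitive monodromy group, except for groups between $A_n^t$ and $S_n\wr S_t$ acting on $t$-tuples of $k$-subsets. Theorem \ref{thm:product} may be compared with the fibered power theorem of Caporaso--Harris--Mazur \cite{CHM} and Abramovich \cite{Abr1}. There the fibers have positive dimension, and the number of factors is allowed to depend on the family.

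Theorem \ref{thm:product} leads to a bound for subfields that involves no Galois hypothesis.

\begin{thm}\label{thm:fields}
Let $L$ be the function field of an $r$-dimensional complex variety that dominates no positive dimensional variety of general type, for example $L=\C(s_1,\ldots,s_r)$. For any field $\C\subseteq K\subseteq L$, the elements of $L$ of degree at most $d$ over $K$ generate an extension of $K$ whose degree is bounded in terms of $r$ and $d$.
\end{thm}

For curves, the Riemann--Hurwitz formula computes the genus from the ramification averaged over the sheets. In higher dimension this average loses information, since a moving curve can cross the branch locus on unramified sheets only. We show that if the averaged canonical class is big, then the true one is at least $N-(1-\gamma)\ov N$, where $N$ is a nef divisor, $\ov N$ is the average of its conjugates, and $\gamma>0$ is uniform (Proposition \ref{prop:RH}). The uniformity comes from effective birationality \cite{HMX} and from the global generation theorem of Popa and Schnell \cite{PoS}. We then show that a suitable weighted sum of nef divisors on many independent covers is close to its average (Proposition \ref{prop:average}).

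The proof of Theorem \ref{thm:product} uses only published results. To pass to Theorems \ref{thm:spec} and \ref{thm:fields}, we need to bound the rank of finite groups acting on varieties of Kodaira dimension $0$ (Lemma \ref{lem:rank}). This is classical for $r\leq 2$. For larger $r$ we deduce it from results that include the recent preprints \cite{OAI} and \cite{GSS}. Our constants are not explicit, and we do not know whether large alternating groups can be allowed in Theorem \ref{thm:spec}(2).

\subsubsection*{Value sets}
Outside a hypersurface, the exceptional set in Hilbert's theorem is a finite union of value sets of covers. For $r=1$ and large symmetric groups, three value sets account for almost all reducible specializations \cite[Theorem 1.4]{MN}. For general groups their number is unbounded, but we can bound how much they overlap.

\begin{thm}\label{thm:HIT}
Assume the Bombieri--Lang conjecture. Let $h_i:X_i\to\mP^r_\Q$, $i=1,\ldots,n$, be dominant morphisms of degree at most $d$ from integral $r$-dimensional varieties over $\Q$, defining pairwise nonisomorphic extensions of $\Q(\mP^r)$. Then every rational point outside some hypersurface lies in at most $c(r,d)$ of the sets $h_i(X_i(\Q))$.
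\end{thm}

A further application, in the direction of Zieve's conjecture on the near-injectivity of rational functions (see \cite[\S1]{NZ}), is Corollary \ref{cor:roots}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Function fields and ramification}\label{sec:ram}
A \emph{function field} is a finitely generated extension of $\C$. Its dimension and Kodaira dimension are those of its smooth projective models. Until the end of \S\ref{sec:indep} we fix a function field $K$ of dimension $r\geq1$, and a finite Galois extension $\Omega/K$ with group $G$ that contains all extensions under discussion.

A \emph{prime divisor} of $K$ is a prime divisor on some model, identified with its valuation $\ord_D$. Let $\cV$ be the set of valuations of $\Omega$ that extend some $\ord_D$. For $\phi:\cV\to\mathbb R$, let $\ov\phi$ be the average of the $G$-translates of $\phi$. We view $G$-invariant functions on $\cV$ as functions on the prime divisors of $K$. The symbols $\leq$ and $\max$ are meant pointwise on $\cV$.

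For $K\subseteq L\subseteq\Omega$, let $e_L(v)$ be the ramification index of $v$ in $L/K$, and put $\rho_L=1-1/e_L$. An inertia group over $D$ is cyclic, generated by $\tau$, say. As $v$ runs uniformly over the valuations above $D$, the index $e_L(v)$ is distributed as the length of the $\tau$-orbit of a uniformly chosen $K$-embedding $L\to\Omega$. Thus
$$\ov{\rho_L}(D)=1-\frac{\#\{\text{orbits of }\tau\}}{[L:K]}$$
is the normalized Riemann--Hurwitz contribution of $D$. Extensions $L_1,\ldots,L_n$ are linearly disjoint exactly when $G$ is transitive on the product of their sets of embeddings.

\subsection{Divisors}\label{sec:div}
For $f\in\Omega^\times$ let $\dv f$ be the function $v\mapsto v(f)$. For a nonzero finite dimensional $\C$-subspace $V\subset\Omega$ put
$$[V](v)=-\min_{f\in V}v(f).$$
Then $[VW]=[V]+[W]$ and $[V+W]=\max([V],[W])$. By a \emph{divisor} we mean a real linear combination of such functions. Equivalently, it is an $\mathbb R$-Cartier divisor on a model of $\Omega$, identified with its pullbacks to higher models. A divisor is \emph{free} if it is a positive rational multiple of some $[V]$. Free divisors are nef, and they are closed under sums, maxima and averaging. A divisor is \emph{defined over $L$} if it is $\Gal(\Omega/L)$-invariant. It then comes from a model of $L$.

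Intersection numbers are computed on a common model of $\Omega$, and are $G$-invariant. We write $\phi\succeq\psi$ if $\phi-\psi$ is pseudoeffective.

Let $X_V$ be the closure of the image of the rational map to projective space defined by $V$. We call $V$ \emph{big} if $\dim X_V=r$. For a big $V\subset K$ and a prime divisor $D$ of $K$, let $\cO_{V,D}\subset K$ be the local ring of the center of $D$ on $X_V$. It is a localization of $\C[V/f]$, where $f\in V$ has minimal order along $D$. We say that $D$ is \emph{visible} on $X_V$ if its center has dimension $r-1$. Put
$$j_V(D)=\min\{\ord_D(dx_1\wedge\cdots\wedge dx_r)\,:\,x_1,\ldots,x_r\in\cO_{V,D}\}\geq0.$$
When $X_V$ is a model of $K$, this is the Mather discrepancy of \cite{dFEI}. Replacing $V$ by a product $VW$ enlarges $\cO_{V,D}$. Hence it preserves visibility and does not increase $j_V$.

\subsection{Pluricanonical forms}\label{sec:forms}
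Fix a nonzero rational $r$-form $\theta$ on $K$. Put $\kappa(D)=\ord_D\theta$ and $\kappa_L=\kappa+\rho_L$. These functions are not divisors in the above sense when $r>1$. However, on each smooth model of $L$, the function $\kappa_L$ gives the coefficients of the canonical divisor of $\theta$, in the normalization of $\cV$. Therefore:
\begin{equation}\label{equ:gt}
\text{if $\kappa_L\geq\phi$ for a big divisor $\phi$ defined over $L$, then $L$ is of general type.}
\end{equation}
Write $H^0_L(\phi)=\{f\in L^\times:\dv f+\phi\geq0\}\cup\{0\}$ and $H^0=H^0_K$.

A \emph{boundary} is a finitely supported function $B$ from the prime divisors of $K$ to $[0,1]\cap\Q$. Choose a smooth model $X$ on which the components of $B$ are smooth and pairwise disjoint. Then $(X,B)$ is canonical. So if $kB$ is integral and $[V]$ is a Cartier divisor on $X$, then $H^0(k(\kappa+B)+[V])$ is the usual space of sections on $X$. We use the following case of \cite[Variant 1.6]{PoS}, which for $k=1$ and $\Sigma=0$ is due to Koll\'ar.

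\begin{thm}[Popa--Schnell]\label{thm:PS}
Let $\pi:X\to Z$ be a morphism of projective varieties, with $X$ smooth and $\dim Z=r$, and let $\cO(1)$ be very ample on $Z$. Let $k\geq1$, and let $\Sigma\geq0$ be an integral divisor such that $(X,\Sigma/k)$ is log canonical. Then $\pi_*\cO_X(kK_X+\Sigma)\otimes\cO(k(r+1))$ is globally generated.
\end{thm}

\begin{lem}\label{lem:HMX}
There is $m_0=m_0(r)$ such that, for every Galois extension $\Omega'/K$ with $\Omega'$ of general type, some boundary $B\leq\rho_{\Omega'}$ has $H^0(m_0(\kappa+B))$ big.
\end{lem}
\begin{proof}
The canonical ring of $\Omega'$ is integral over its ring of invariants. Hence for some $m$ there is a big $U\subset K$ with $[U]\leq m(\kappa+\rho_{\Omega'})$. For $0\neq f\in U$, the form $f\theta^m$ has order greater than $-m$ along every prime divisor of $K$. It therefore has poles along only finitely many of them \cite[Proposition 2.36]{KM}. Let $B$ be the restriction of $\rho_{\Omega'}$ to the finite set where $[U]>m\kappa$. On a model $X$ as above, $K_X+B$ is big, and its coefficients lie in the set $\{1-1/e\}$, which satisfies the descending chain condition. By \cite[Theorem 1.3]{HMX}, the system $|\lfloor m_0(K_X+B)\rfloor|$ is birational for an integer $m_0$ depending only on $r$.
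\end{proof}

\subsection{Subfields of general type}\label{sec:gt}
We count $\C$ as a field of general type. A compositum of subfields of general type is of general type \cite{Abr2}, and so is a finite extension of such a field. Hence every function field $L$ has a largest subfield $L^{\gt}$ of general type. It is algebraically closed in $L$, is stable under the $\C$-automorphisms of $L$, and increases with $L$. The hypothesis of Theorem \ref{thm:fields} says that $L^{\gt}=\C$.

\begin{lem}\label{lem:rank}
There is $b=b(r)$ such that, for every function field $L$ of dimension at most $r$, every finite elementary abelian group of automorphisms of $L$ that fixes $L^{\gt}$ pointwise has rank at most $b$.
\end{lem}
The proof, which assembles known results, is given in Appendix \ref{sec:appendix}.

\section{The averaged branch divisor}\label{sec:RH}

The aim of this section is the following substitute for the Riemann--Hurwitz formula. Its hypothesis involves $L$ only through the orbit counts $\ov{\rho_L}$.

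\begin{prop}\label{prop:RH}
For all $r,m\geq1$ there is $\gamma>0$ with the following property. Let $L/K$ be an extension, and let $B\leq\ov{\rho_L}$ be a boundary such that $H^0(m(\kappa+B))$ is big. Then there are a free divisor $N$ defined over $L$, with $\ov N$ big, and a divisor $R$ defined over $K$, such that
$$\kappa_L\geq N-\ov N+R\qquad\text{and}\qquad R\succeq\gamma\ov N.$$
\end{prop}

For $r=1$ the divisor $N-\ov N$ has degree $0$, and the conclusion gives that $L$ has genus at least $2$. For $r>1$, the difficulty is that components of $B$ may be contracted by the given linear system. The next lemma discards some components and extracts the others, at bounded cost.

\begin{lem}\label{lem:visible}
Given $r$ and $m$, put $k=(r+2)m+1$. There is $l=l(r,m)$ with the following property. If $B$ is a boundary and $H^0(m(\kappa+B))$ is big, then there are a boundary $B'\leq(1-1/k)B$ and a big subspace $V\subseteq H^0(l(\kappa+B'))$ such that every component of $B'$ is visible on $X_V$.
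\end{lem}
\begin{proof}
\emph{Step I: Discarding components.}
Choose $f_0,\ldots,f_r\in H^0(m(\kappa+B))$ with $f_1/f_0,\ldots,f_r/f_0$ algebraically independent, and let $U$ be their span. Define $J\in K^\times$ by
$$J\theta=f_0^{r+1}\,d(f_1/f_0)\wedge\cdots\wedge d(f_r/f_0).$$
Permuting the $f_i$ changes $J$ at most by a sign. So at a given $D$ we may assume that $f_0$ has minimal order, and we find $\dv J+\kappa=j_U-(r+1)[U]$. The space $V_0=JU$ has $j_{V_0}=j_U$, and hence
\begin{equation}\label{equ:jac}
[V_0]=\kappa+(r+2)[U]-j_{V_0}\leq k\kappa+(k-1)B-j_{V_0}.
\end{equation}
Put $\Sigma=\max(0,[V_0]-k\kappa)$ and $B'=\Sigma/k$. Then $\Sigma$ is integral, $B'\leq(1-1/k)B$, and $V_0\subseteq H^0(k(\kappa+B'))$. By \eqref{equ:jac}, every component $D$ of $\Sigma$ has $j_{V_0}(D)<k$. Fix a general $h\in V_0$, so that $\ord_Dh=-(k\kappa+\Sigma)(D)$ for each of these finitely many $D$.

\emph{Step II: Lowering $j$.}
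Let $V\subseteq H^0(n(\kappa+B'))$ be big. For $0\leq i\leq r-2$, let $\Sigma_i$ be the sum of the components of $\Sigma$ whose center on $X_V$ has dimension $i$, each taken once. Put
\begin{align*}
F&=H^0\bigl(k\kappa+\Sigma+k(r+1)[V]\bigr),\\
F_i&=H^0\bigl(k\kappa+\Sigma-\Sigma_i+k(r+1)[V]\bigr)\subseteq F.
\end{align*}
These spaces are nonzero by Theorem \ref{thm:PS}. The product $V'=VFF_0\cdots F_{r-2}$ lies in $H^0(n'(\kappa+B'))$, where $n'=n+rk(1+(r+1)n)$. We claim that $j_{V'}(D)<j_V(D)$ for every component $D$ of every $\Sigma_i$.

Write $\cO=\cO_{V,D}$ and $\cO'=\cO_{V',D}$. Let $\fm$ be the maximal ideal of $\cO$, and let $\xi\in X_V$ be the corresponding point. Take a smooth model $\pi:X\to X_V$ on which the components of $\Sigma$ are smooth and disjoint. By Theorem \ref{thm:PS}, the module $\cO F_i$ consists of all functions that satisfy the inequalities defining $F_i$ along those prime divisors of $X$ whose image contains $\xi$.

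Choose $f\in V$ of minimal order along $D$. Then $u=hf^{k(r+1)}$ lies in $F$, and has the least order along $D$ that the definition of $F$ allows. A component of $\Sigma_i$ whose image contains $\xi$ has the closure of $\xi$ as its image, by dimension. So the elements of $\fm$ vanish along it, and therefore $\fm u\subseteq\cO F_i$. Let $w\in F_i$ have minimal order along $D$, and put $z=w/u$. The ring $\cO'$ contains $\cO$, $F/u$ and $F_i/w$. It follows that
$$z\in\cO',\qquad \ord_Dz\geq1,\qquad \fm\subseteq z\cO'.$$

The residue field of $\cO$ has transcendence degree $i$. By Nakayama's lemma, the module of differentials of $\cO$ is generated by $d\fm$ together with $i$ further exact differentials. As $i\leq r-2$, the minimum defining $j_V(D)$ is attained by a form $dx_1\wedge\cdots\wedge dx_r$ with $x_1,x_2\in\fm$. Write $x_1=zy_1$ and $x_2=zy_2$ with $y_1,y_2\in\cO'$. Then
$$dx_1\wedge dx_2=z\,(z\,dy_1\wedge dy_2+y_2\,dy_1\wedge dz+y_1\,dz\wedge dy_2).$$
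Hence $j_V(D)\geq\ord_Dz+j_{V'}(D)$, which proves the claim.

\emph{Step III: Conclusion.}
Apply Step II $k$ times, starting from $V_0$. A component of $\Sigma$ that is visible at some stage remains so. For one that is never visible, the nonnegative integer $j$ would start below $k$ and decrease $k$ times, which is impossible. The final value of $n$ depends only on $r$ and $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:RH}]
Take $l$ and $V$ from Lemma \ref{lem:visible}, and replace $B$ by $B'$. Put $a=(r+1)l+1$, and consider the free divisors
$$P=\frac1{al}\bigl[H^0(al(\kappa+B))\bigr],\qquad M=\bigl[H^0_L(\kappa_L+(r+1)[V])\bigr],\qquad S=P+(r+1)[V].$$
We have $[V]\leq lP$, so $P$ is big. We also have $P\leq\kappa+B$.

By definition,
\begin{equation}\label{equ:M}
M-(r+1)[V]\leq\kappa_L.
\end{equation}
Equality holds at every valuation above a component $D$ of $B$. Indeed, the map from a model of $L$ to $X_V$ is generically finite, and hence finite over the center of $D$, which is a point of codimension one. So Theorem \ref{thm:PS}, with $k=1$ and $\Sigma=0$, shows that the sections defining $M$ generate along each prime divisor above $D$.

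Choose $0\neq J\in H^0(\kappa+(r+1)[V])$, again by Theorem \ref{thm:PS}. Then $J\in H^0(a(\kappa+B))$, so
$$\Pi:=aP+\dv J\geq0.$$
The divisor $\Pi$ is free, $G$-invariant, and linearly equivalent to $aP$. Put $\phi=M-S$. Since $M\geq-\dv J$ and $S\leq aP$, we obtain
\begin{equation}\label{equ:phi}
-\Pi\leq\phi\leq\kappa_L-P.
\end{equation}
At a component of $B$, the equality in \eqref{equ:M} gives
\begin{equation}\label{equ:onB}
\ov\phi=\kappa+\ov{\rho_L}-P\geq\ov{\rho_L}-B\geq0.
\end{equation}
This is the only use of the hypothesis $B\leq\ov{\rho_L}$.

We now raise $\phi$ where its average is too negative. With $T=2a$, put
$$\xi=\max(0,\,T\ov\phi+\Pi),\qquad \psi=\max(\phi,-\xi).$$
We claim that
\begin{equation}\label{equ:psi}
\psi\leq\kappa_L-P\qquad\text{and}\qquad\ov\psi\geq-\Pi/T.
\end{equation}
Above a component of $B$ we have $\xi\geq\Pi$ by \eqref{equ:onB}, so $\psi=\phi$ by \eqref{equ:phi}. At all other valuations, $-\xi\leq0\leq\kappa-P\leq\kappa_L-P$. This proves the first inequality. For the second, note that $\xi$ is $G$-invariant. Where $\xi=0$ we have $\ov\psi\geq0$, and where $\xi>0$ we have $\ov\psi\geq\ov\phi>-\Pi/T$.

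Next, $\psi+\xi=\max(0,\ \phi,\ \phi+T\ov\phi+\Pi)$. Therefore
$$N_1:=P+\psi+\xi+(T+1)S=P+\max\bigl((T+1)S,\ M+TS,\ M+T\ov M+\Pi\bigr)$$
is free and defined over $L$. It differs from $\psi$ by a $G$-invariant divisor, so $N_1-\ov{N_1}=\psi-\ov\psi$. Now \eqref{equ:psi} and \eqref{equ:M} give, respectively,
\begin{align*}
\kappa_L&\geq N_1-\ov{N_1}+(P-\Pi/T),\\
\kappa_L&\geq M-\ov M+(\ov M-aP).
\end{align*}
Add these with weights $1-\epsilon$ and $\epsilon$, where $\epsilon=1/(8a)$. The result is $\kappa_L\geq N-\ov N+R$, with $N=(1-\epsilon)N_1+\epsilon M$. Since $P-\Pi/T$ is numerically equivalent to $P/2$, the divisor $R$ is numerically equivalent to $(\frac38-\frac\epsilon2)P+\epsilon\ov M$. In particular $R\succeq\epsilon(P+\ov M)$.

It remains to bound $\ov N$. By \eqref{equ:phi} we have $S\leq M+\Pi$, and hence also $S\leq\ov M+\Pi$. Thus $N_1\leq P+M+T\ov M+(T+1)\Pi$, which yields
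$$\bigl(1+a(T+1)\bigr)(P+\ov M)\succeq\ov N.$$
So $\gamma=\epsilon/(1+a(T+1))$ works, and it depends only on $r$ and $m$. Finally, $\ov N$ is the sum of $(1-\epsilon)P$ and a nef divisor, so it is big.
\end{proof}

\section{Nef divisors and ramification in independent covers}\label{sec:indep}

On a single cover, the term $N-\ov N$ in Proposition \ref{prop:RH} need not be small. The following proposition shows that these terms nearly cancel across many independent covers. The divisors involved may have very different sizes, so the weights have to be chosen accordingly. Our choice is modeled on the Lewis weights of convex geometry.

\begin{prop}\label{prop:average}
Let $L_1,\ldots,L_s$ be linearly disjoint extensions of $K$, with $s>r^2$. For each $j$, let $N_j$ be a nef divisor defined over $L_j$ with $\ov{N_j}$ big. Then there are positive weights $w_j$ with sum $1$ such that $N=\sum_jw_jN_j$ satisfies
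$$N\succeq\bigl(1-2(r^2/s)^{1/r}\bigr)\,\ov N.$$
\end{prop}
\begin{proof}
For $r=1$, the divisors $N$ and $\ov N$ have the same degree, so assume $r\geq2$. Put $A_j=\ov{N_j}$, $A=\sum w_jA_j$ and $\eta=r^2/s$. Since each $A_j$ is nef and big, the function $A^r$ attains a minimum on the set of positive weights with $\prod w_j=1$. At this minimum $w_jA_j\cdot A^{r-1}$ is independent of $j$, and so equals $A^r/s$. This remains true after rescaling the weights to have sum $1$. The Hodge index inequality then gives
$$(w_jA_j)^2\cdot A^{r-2}\leq A^r/s^2.$$
So in the expansion of $A^r$, the terms with a repeated index contribute at most $\binom r2A^r/s\leq\eta A^r$.

Let $j_1,\ldots,j_r$ be distinct. By linear disjointness, any tuple of conjugates of $N_{j_1},\ldots,N_{j_r}$ is the translate of $(N_{j_1},\ldots,N_{j_r})$ by a single element of $G$. Averaging over all such tuples shows that
$$N_{j_1}\cdots N_{j_r}=A_{j_1}\cdots A_{j_r}.$$
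The remaining terms of $N^r$ are nonnegative, so $N^r\geq(1-\eta)A^r$.

Since $A$ is $G$-invariant, $N\cdot A^{r-1}=A^r$. The sequence $N^i\cdot A^{r-i}$ is log-concave \cite[\S1.6]{Laz}, and is therefore nonincreasing. Dividing all intersection numbers by $A^r$, we have
$$1-\eta\leq N^r\leq N^{r-1}\cdot A\leq A^r=1.$$
Let $\sigma$ be the largest real number with $N\succeq\sigma A$. Diskant's inequality for nef and big classes \cite[Theorem F]{BFJ} reads, in this normalization,
$$\bigl((N^{r-1}\cdot A)^{1/(r-1)}-\sigma\bigr)^r\leq(N^{r-1}\cdot A)^{r/(r-1)}-N^r.$$
The right side is at most $\eta$. Hence $\sigma\geq1-\eta-\eta^{1/r}\geq1-2\eta^{1/r}$.
\end{proof}

The next lemma supplies the hypothesis of Proposition \ref{prop:RH}.

\begin{lem}\label{lem:ram}
For all $0<\beta,\delta<1$ there is $n$ with the following property. Let $L_1,\ldots,L_n$ be linearly disjoint extensions of $K$, with fixed point ratios at most $\beta$, Galois closures $\Omega_1,\ldots,\Omega_n$, and compositum $L$. Then
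$$\ov{\rho_L}\geq\frac{1-\delta}{n}\sum_{j=1}^n\rho_{\Omega_j}.$$
\end{lem}
\begin{proof}
Choose an integer $q$ with $2/q\leq\delta(1-\beta)/2$, and then $n$ with $q\beta^{n/q}\leq1/q$. Fix $D$ and a generator $\tau$ of an inertia group over $D$. Let $e_j$ be the order of $\tau$ on $\Omega_j$, and put $\mu=\frac1n\sum(1-1/e_j)$. Choose embeddings of the $L_j$ uniformly and independently, and let $e$ be the length of the $\tau$-orbit of the resulting tuple. By \S\ref{sec:ram}, $\ov{\rho_L}(D)$ is the expectation of $1-1/e$.

If $\mu>0$, then $\Pr(e\geq2)\geq1-\beta$, so $\ov{\rho_L}(D)\geq(1-\beta)/2$. We may therefore assume $\mu\geq(1-\beta)/2$.

Let $s_t$ be the number of $j$ with $e_j\geq t$. For $1\leq u<t$, the element $\tau^u$ is nontrivial on at least $s_t$ of the fields $\Omega_j$, so $\Pr(e=u)\leq\beta^{s_t}$. It follows that
$$\Pr(e\geq t)\geq s_t/n-1/q\qquad\text{for }2\leq t\leq q.$$
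Indeed, this is trivial if $s_t\leq n/q$, and otherwise $\Pr(e<t)\leq q\beta^{n/q}\leq1/q$. Using $1-1/e=\sum_{t=2}^e\frac1{t(t-1)}$, we conclude that
$$\ov{\rho_L}(D)\geq\sum_{t=2}^q\frac{s_t/n-1/q}{t(t-1)}\geq\mu-\frac2q\geq(1-\delta)\mu.\qedhere$$
\end{proof}

\section{Proofs of Theorems \ref{thm:product} and \ref{thm:fields}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $m_0$ be as in Lemma \ref{lem:HMX}, and let $k,l$ be the integers attached to $(r,m_0)$ by Lemma \ref{lem:visible}. Take $n$ from Lemma \ref{lem:ram} with $\delta=1/k$, and take $\gamma$ from Proposition \ref{prop:RH} for the pair $(r,nl)$. Choose $s>r^2$ with $2(r^2/s)^{1/r}<\gamma$. We show that $m=ns$ works.

Let $K=\C(Y)$, and let $\Omega_i$ be the Galois closure of $\C(X_i)/K$. By Lemmas \ref{lem:HMX} and \ref{lem:visible}, there are boundaries $B_i\leq(1-\delta)\rho_{\Omega_i}$ and big spaces $V_i\subseteq H^0(l(\kappa+B_i))$. Divide the indices into $s$ blocks $I_1,\ldots,I_s$ of size $n$, and let $L_j$ be the compositum of the fields $\C(X_i)$, $i\in I_j$.

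Fix $j$ and put $B=\frac1n\sum_{i\in I_j}B_i$. Then $B\leq\ov{\rho_{L_j}}$ by Lemma \ref{lem:ram}, and $H^0(nl(\kappa+B))$ contains the big space $\prod_{i\in I_j}V_i$. So Proposition \ref{prop:RH} applies to $L_j$, and provides divisors $N_j$ and $R_j$.

Take weights $w_j$ from Proposition \ref{prop:average}, and put $N=\sum w_jN_j$. The compositum $L$ of the $L_j$ has $\kappa_L\geq\kappa_{L_j}$ for every $j$. Hence
$$\kappa_L\geq N-\ov N+\sum_jw_jR_j\succeq\bigl(\gamma-2(r^2/s)^{1/r}\bigr)\ov N.$$
The middle divisor is thus big, and it is defined over $L$. By \eqref{equ:gt}, $L$ is of general type.
\end{proof}

We next remove the assumption on the Galois closures, at the price of passing to a subfield.

\begin{thm}\label{thm:ff}
For all $r\geq0$ and $d\geq2$ there is $m=m(r,d)$ with the following property. Let $K$ be a function field of dimension at most $r$, and let $L_1,\ldots,L_m$ be nontrivial finite extensions of $K$. Suppose that either
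\begin{enumerate}
\item[(i)] they are linearly disjoint and have degree at most $d$; or
\item[(ii)] they are minimal, their Galois closures are distinct, and their monodromy groups are nonabelian simple groups other than $A_n$, $n>d$.
\end{enumerate}
Then $(L_1\cdots L_m)^{\gt}\neq\C$.
\end{thm}
\begin{proof}
We use induction on $r$, for all $d$ at once. For $r=0$ there are no nontrivial extensions, and $m=1$ works.

For a set $I$ of indices, let $L_I$ be the compositum of the $L_i$, $i\in I$. Let $\Omega_I$ be its Galois closure over $K$, and $G_I=\Gal(\Omega_I/K)$. In case (ii), $G_I$ is the direct product of the corresponding simple groups, so the $L_i$ are linearly disjoint in both cases. Put $K_I=K\cap\Omega_I^{\gt}$, and let $\Gamma_I$ be the kernel of the action of $G_I$ on $\Omega_I^{\gt}$. Then $\Omega_I^{\gt}/K_I$ is Galois with group $G_I/\Gamma_I$. For a subfield $E=\Omega_I^H$, the field $E^*=E\cap\Omega_I^{\gt}$ therefore satisfies
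\begin{equation}\label{equ:descent}
[E^*:K_I]=[KE^*:K]=[G_I:H\Gamma_I].
\end{equation}

\emph{The kernels are small.}
By Lemma \ref{lem:rank}, the elementary abelian subgroups of $\Gamma_I$ have rank at most $b$. In case (i), $\Gamma_I$ has exponent dividing $d!$, so its abelian subgroups have order at most $(d!)^b$. A maximal abelian normal subgroup of a finite $p$-group is self-centralizing. Hence the Sylow subgroups of $\Gamma_I$ have bounded order, and $|\Gamma_I|\leq C$ for some $C=C(r,d)$. In case (ii), $\Gamma_I$ is a product of some of the simple factors of $G_I$. Each factor contains an involution, so at most $b$ of them occur. Fix $n_0>b$ with $2^{n_0}>C$.

\emph{Choosing blocks.}
Let $s(n)$ be a function to be specified below. Put $n_{t+1}=s(n_t)n_t$ and $m=n_{r+1}$. The fields $K_I$ increase with $I$ and are algebraically closed in $K$, so a proper inclusion between them raises the dimension. Split the index set into parts of size $n_r$. If some part has a smaller field than the whole set, split that part into parts of size $n_{r-1}$, and continue. The dimension cannot drop $r+1$ times. So for some $n\in\{n_0,\ldots,n_r\}$ we obtain $s=s(n)$ disjoint sets $I_1,\ldots,I_s$ of size $n$ with a common field $K^*=K_{I_j}$.

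\emph{The case $K^*=K$.}
Here each $\Omega_{I_j}$ is of general type. In case (i), the fixed point ratio of $L_{I_j}/K$ is at most $1-d^{-n}$. In case (ii), $G_{I_j}$ acts by the product action. Its fixed point ratio is thus the largest of those of the factors, which is at most $\max(2/3,1-1/d!)$ by \cite{LS}. If $s(n)$ is large enough in terms of $r,d,n$, then Theorem \ref{thm:product} shows that $L_{I_1}\cdots L_{I_s}$ is of general type.

\emph{The case $K^*\neq K$.}
Here $\dim K^*<r$. In case (i), put $E_j=L_{I_j}$. By \eqref{equ:descent}, the degree of $E_j^*/K^*$ is at most $d^n$ and at least $2^n/C>1$. The fields $KE_j^*$ are linearly disjoint over $K$, so by \eqref{equ:descent} the $E_j^*$ are linearly disjoint over $K^*$.

In case (ii), put $E_j=L_i$ for some $i\in I_j$ whose simple factor does not occur in $\Gamma_{I_j}$. Then $E_j^*/K^*$ is a minimal extension with the same monodromy group as $E_j/K$, and $KE_j^*=E_j$. In particular the Galois closures of the $E_j^*$ are distinct.

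In both cases the induction hypothesis applies to the extensions $E_j^*/K^*$, provided that $s(n)\geq m(r-1,d^n)$. Their compositum lies in $L_1\cdots L_m$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
We use induction on $d$, the case $d=1$ being trivial. Let $\mathcal A$ be the set of elements of $L$ of degree at most $d$ over $K$. As $L^{\gt}=\C$, Theorem \ref{thm:ff} shows that a linearly disjoint family of nontrivial extensions $K(\alpha)$, $\alpha\in\mathcal A$, has fewer than $m(r,d)$ members. Let $K_1$ be the compositum of a maximal such family, so that $[K_1:K]\leq d^{m(r,d)}$. By maximality, every $\alpha\in\mathcal A$ has degree at most $d-1$ over $K_1$. The induction hypothesis bounds $[K_1(\mathcal A):K_1]$, and hence $[K(\mathcal A):K]$ is bounded.
\end{proof}

\section{Hilbert irreducibility}\label{sec:Hilbert}

Let $\Omega$ now be the splitting field of $f$ over $\Q(\bt)$. For $H\leq G$, let $X_H\to\mP^r_\Q$ be the normalization of $\mP^r_\Q$ in $\Omega^H$. For $\bt_0$ outside a hypersurface, the Galois group of $f(\bt_0,x)$ is a decomposition group over $\bt_0$. It lies in a conjugate of $H$ if and only if $\bt_0$ lifts to a rational point of $X_H$, see \cite[\S3.3]{Ser}.

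\begin{proof}[Proof of Theorem \ref{thm:spec}]
In case (a), $\Omega^H$ embeds in $\Q(\bs)$, so $X_H$ is unirational over $\Q$. In both cases $X_H(\Q)$ is Zariski dense, so $X_H$ is geometrically irreducible. Put $L=\C(X_H)$ and $K=\C(\bt)$.

We claim that $L^{\gt}=\C$. In case (a) this follows from unirationality. In case (b), a dominant rational map over $\C$ from $X_H$ to a positive dimensional variety of general type could be spread out and specialized to one over a number field. Its target would have dense rational points, contrary to the Bombieri--Lang conjecture.

Extending the constants to $\C$ preserves the degrees of the subextensions of $\Omega^H/\Q(\bt)$. So by Theorem \ref{thm:fields}, the intersection of all subgroups of index at most $d$ that contain $H$ has index at most some $c_0(r,d)$. It has at most $2^{c_0}$ overgroups, which gives (1).

For (2), let $\Gamma_1,\ldots,\Gamma_m$ be distinct normal subgroups as in the statement, with $H\Gamma_i\neq G$. Choose maximal subgroups $H_i\supseteq H\Gamma_i$. Let $G^0\lhd G$ be the geometric Galois group. Then $HG^0=G$, since $X_H$ is geometrically irreducible, and so $G^0\not\subseteq\Gamma_i$ for each $i$. The group $G$ maps onto $\prod_iG/\Gamma_i$. The image of $G^0$ is normal and projects nontrivially to every factor, so it is the whole product. Hence the subextensions $\C(X_{H_i})/K$ of $L/K$ satisfy condition (ii) of Theorem \ref{thm:ff}. As $L^{\gt}=\C$, that theorem bounds $m$ in terms of $r$ and $d$.
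\end{proof}

The same proof, with the same constant, works over every number field.

\begin{proof}[Proof of Theorem \ref{thm:HIT}]
Let $f$ be a polynomial whose splitting field contains all the fields $\Q(X_i)$. These correspond to pairwise nonconjugate subgroups $H_i\leq G$ of index at most $d$. Remove a hypersurface outside which the $h_i$ are finite \'etale and the above description of Galois groups is valid. Since $G$ has finitely many subgroups, we may enlarge the hypersurface so that the Galois group $H$ at any remaining point $\bt_0$ occurs on a Zariski dense set. If $\bt_0\in h_i(X_i(\Q))$, then $H$ lies in a conjugate of $H_i$. By Theorem \ref{thm:spec}(1), this happens for at most $c(r,d)$ indices $i$.
\end{proof}

Theorem \ref{thm:fields} also applies over intermediate fields. This bounds the number of rational roots for wreath products, such as the groups $S_d\wr\cdots\wr S_d$ that arise from iteration.

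\begin{cor}\label{cor:roots}
Suppose that $G$ acts on the roots of $f$ as an imprimitive wreath product $G_0\wr G_1$, where $G_0$ is transitive of degree $d\geq2$ and $G_1$ is arbitrary. If $H$ satisfies \emph{(a)} or \emph{(b)} of Theorem \ref{thm:spec}, then the number of roots fixed by $H$ is bounded in terms of $r$ and $d$.
\end{cor}
\begin{proof}
Suppose that $H$ fixes roots $x_1,\ldots,x_s$ lying in distinct blocks. Let $G'\supseteq H$ be the subgroup preserving each of these blocks. It is transitive on their product. So the $x_i$ have degree $d$ over $\Omega^{G'}$, and they generate an extension of degree $d^s$ inside $\Omega^H$. Since $\C(X_H)^{\gt}=\C$, Theorem \ref{thm:fields} bounds $s$.
\end{proof}

The constant in Theorem \ref{thm:spec} has to depend on both $r$ and $d$.

\begin{exam}
Put $t_i=s_i^2+s_i^{-2}$ for $i=1,\ldots,r$. Then $\Q(\bs)/\Q(\bt)$ is Galois with group $(\mathbb Z/2)^{2r}$. The trivial subgroup satisfies (a), and it lies in $4^r-1$ subgroups of index $2$. So $c(r,2)$ grows at least exponentially with $r$. For $r=1$ and $f=x^{d!}-t$, the stabilizer of a root satisfies (a), and it lies in a subgroup of each index from $1$ to $d$.
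\end{exam}

\appendix
\section{Proof of Lemma \ref{lem:rank}}\label{sec:appendix}

We use the following results.
\begin{enumerate}
\item[(A1)] A finite group acting on a smooth projective rationally connected $n$-fold has a subgroup with a fixed point whose index is bounded in terms of $n$. See \cite[Theorem 4.2]{PrS}, combined with \cite{Bir}.
\item[(A2)] A smooth projective variety with pseudoeffective canonical class has nonnegative Kodaira dimension, and nef log canonical divisors of projective log canonical pairs with rational boundary are semiample \cite{OAI}. By \cite{Has}, a projective klt pair with rational boundary and pseudoeffective log canonical class therefore has a good minimal model.
\item[(A3)] On a projective klt $n$-fold with $K\sim_\Q0$, each K\"ahler class contains a unique singular Ricci-flat metric \cite{EGZ}. The metric completion of the regular locus is a compact $\mathrm{RCD}(-1,2n)$ space \cite{GSS}, see also \cite{FGSW}.
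\item[(A4)] Let a discrete group of measure preserving isometries of an $\mathrm{RCD}(-1,2n)$ space be generated by elements moving a given point by at most $1$. Then it is generated by a number of elements bounded in terms of $n$. This is the finite generation theorem of Kapovitch and Wilking \cite{KW}, as extended in \cite{SZ}.
\end{enumerate}

Let $E$ be an elementary abelian group as in the lemma. Define a chain $L=L_0\supsetneq L_1\supsetneq\cdots$ as follows. If $L_i$ is uniruled, let $L_{i+1}$ be the function field of the base of its maximal rationally connected fibration. Otherwise $L_i$ has nonnegative Kodaira dimension, by \cite{BDPP} and (A2). In that case we stop if $L_i$ is of general type, and take the base of the Iitaka fibration if it is not.

The chain is $E$-stable and has at most $r$ steps. It ends in a subfield of $L^{\gt}$, on which $E$ acts trivially. Filter $E$ by the kernels of its actions on the $L_i$. Each successive quotient acts faithfully on a very general fiber of the corresponding fibration. So it suffices to bound the rank of an elementary abelian group $E$ acting faithfully on a smooth projective $n$-fold $X$, with $n\leq r$, that is rationally connected or has Kodaira dimension $0$.

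In the first case, (A1) gives a subgroup of bounded index that acts faithfully on a tangent space. That subgroup has rank at most $n$.

In the second case, let $\Delta$ be the branch divisor of $X\to X/E$, with coefficients $1-1/e$. The pair $(X/E,\Delta)$ is klt of Kodaira dimension $0$. By (A2) it has a minimal model $(Y,\Delta_Y)$ with $K_Y+\Delta_Y\sim_\Q0$. Let $X'$ be the normalization of $Y$ in $\C(X)$. The map $X/E\dashrightarrow Y$ extracts no divisors, so $\Delta_Y$ is the branch divisor of $X'\to Y$. Hence $X'$ is klt and $K_{X'}\sim_\Q0$.

The group $E$ acts faithfully on $X'$ and preserves an ample class. By uniqueness, it preserves the Ricci-flat metric in that class. Rescale the class so that the diameter is at most $1$. Then (A3) and (A4) bound the number of generators of $E$ in terms of $n$. \qed

\end{document}
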